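# Coarse superrigidity for symmetric spaces of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fisher and Whyte proved an obstruction theorem and a rigidity theorem for quasi-isometric embeddings between symmetric spaces of equal rank. We replace their obstruction by a necessary and sufficient algebraic condition. For split domains, the same condition decides the existence of coarse embeddings into targets of arbitrary rank. We also prove that every coarse embedding between irreducible higher rank symmetric spaces with the same Weyl pattern is at bounded distance from a totally geodesic embedding.

## 1. Introduction

All symmetric spaces are of noncompact type. Let $X,Y$ be two such spaces and $G,H$ the identity components of their isometry groups. Let $S=NA$ and $S'=N'A'$ be the solvable parts of Iwasawa decompositions. We identify $X$ with $S$ and $Y$ with $S'$.

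An **AN-map** is an injective Lie homomorphism $S\to S'$ taking $A$ into $A'$. A map $f$ is a **coarse embedding** if
$$\rho_-(d(x,y))\le d(fx,fy)\le\rho_+(d(x,y))$$
for some nondecreasing functions $\rho_\pm$ tending to infinity.

### Known results

Building on Kleiner–Leeb [KL] and Eskin–Farb [EF], Fisher and Whyte [FW, Theorem 1.8] proved the following for irreducible $X,Y$ of equal rank at least two.

1. A quasi-isometric embedding $X\to Y$ can exist only if the pattern of Weyl hyperplanes of $X$ embeds linearly in that of $Y$.
2. If all such linear embeddings are conformal, every quasi-isometric embedding is at bounded distance from a totally geodesic one.

They also showed that AN-maps give exotic quasi-isometric embeddings. Nguyen [N] treated reducible spaces, and Bader–Bensaid–Petyt [BBP, Appendix] treat spaces of the same spherical type. All these results concern quasi-isometric embeddings in equal rank.

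For coarse embeddings between higher rank spaces, the results I know are numerical obstructions. They are the dimension, the rank (Bensaid [B]), and the invariants of Hume–Mackay–Tessera [HMT].

Fisher and Whyte ask four questions in [FW, §5] that concern us here.

- Does a quasi-isometric embedding force the existence of an AN-map?
- Does an embedding in $Y\times\mathbb R^d$ force one in $Y$?
- Are all quasi-isometric embeddings $X\to X\times\mathbb R$ Lipschitz graphs?
- What can be said about coarse embeddings?

### New results

**Theorem A.** *Let $X$ have no rank one factors, and let $Y$ have any rank. Suppose $X$ coarsely embeds in some $Y\times\mathbb R^d$. Then there are an injective linear map $L:\mathfrak a\to\mathfrak a'$, a subalgebra $\mathfrak l\subset\mathfrak n'$ normalized by $L\mathfrak a$, and an $\mathfrak a$-equivariant surjective homomorphism $\pi:\mathfrak l\to\mathfrak n$, such that every weight of $\ker\pi$ is a positive multiple of a simple root of $G$.*

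**Theorem B.** *Let $X$ have no rank one factors. Consider the statements:*

- *(a) there is an AN-map $X\to Y$;*
- *(b) $X$ quasi-isometrically embeds in $Y$;*
- *(c) $X$ coarsely embeds in $Y\times\mathbb R^d$ for some $d\geq0$.*

*Then:*

1. *If $G$ is $\mathbb R$-split, all three are equivalent, for $Y$ of any rank.*
2. *If $X$ and $Y$ have equal rank, (a) and (b) are equivalent. They are also equivalent to (c), except possibly when $H$ has a non-reduced root system and $G$ has a non-split factor of type $A_2$.*

**Theorem C.** *Let $X$ be irreducible of rank at least two. Let $Y$ have the same rank and the same number of Weyl hyperplanes. Then every coarse embedding $X\to Y\times\mathbb R^d$, $d\ge0$, is at bounded distance from a map $(j,h)$, where $j:X\to Y$ is a totally geodesic homothetic embedding and $h$ is Lipschitz.*

Theorem C applies, for example, to $SL_n(\mathbb R)\to SL_n(\mathbb C)$ for $n\ge3$. With $Y=X$ it answers the question on Lipschitz graphs for irreducible $X$ of higher rank. Here and below we name spaces by their groups.

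**Corollary D.**

1. *If an irreducible $X$ of rank at least two coarsely embeds in $Y\times\mathbb R^d$, then a single irreducible factor of $Y$ has rank, and height of highest root, at least those of $X$. In particular, $X$ does not coarsely embed in any finite product of rank one symmetric spaces or hyperbolic groups.*
2. *For $n\ge2$, $Sp_{2n}(\mathbb R)$ coarsely embeds in $SL_m(\mathbb R)$ if and only if $m\ge2n$.*
3. *For $n\ge4$ and $p\le q$, $SL_{n+1}(\mathbb R)$ coarsely embeds in $SO(p,q)$ if and only if $p\ge n+1$.*

In part 3 with $p=n<q$, the Weyl patterns do embed, so the criterion of [FW] gives no obstruction.

**Scope.** Theorem B fails in rank one: $\mathbb CH^2$ quasi-isometrically embeds in some real hyperbolic space [BoS], but no AN-map exists. We do not treat buildings. Theorem C does not cover targets with more hyperplanes, such as $D_n\to B_n$, where [FW] proves rigidity for quasi-isometric embeddings.

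**Sources of ideas.** Invariant measures on a space of normalized maps come from Shalom [S]. They were recently used to study height functions of quasi-isometries of solvable groups in [O]. Lemma 2 is a deterministic form of the Oseledets theorem for commuting maps. Maps with subexponential fibres appear in [BuS]. The passage from unipotent subgroups to $G$ in §6 follows the pattern of Margulis's proof of superrigidity.

## 2. Preliminaries

Let $\Sigma,\Sigma^+,\Pi$ be the restricted, positive and simple roots of $G$, and let $\mathfrak a^+$ be the open positive chamber. Primes refer to $H$. For indivisible $\alpha\in\Sigma^+$ put $\mathfrak u_\alpha=\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha}$ and $U_\alpha=\exp\mathfrak u_\alpha$.

A *simple ray* is a set $\mathbb R_{>0}\alpha$ with $\alpha\in\Pi$. Let $\mathfrak d\subset\mathfrak n$ be the sum of the root spaces off the simple rays, and put $D=\exp\mathfrak d$. Then
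$$N/D=\prod_{\alpha\in\Pi}U_\alpha .$$

Write $e^v=\exp v$ for $v$ in $\mathfrak a$ or $\mathfrak a'$. Define a Lipschitz homomorphism $b:S'\to\mathfrak a'$ by $b(ne^v)=v$. We use the following standard facts, in both $G$ and $H$.

**(F1)** We have $1+d(1,ne^v)\asymp 1+|v|+\log(1+|\log n|)$. In particular, AN-maps are quasi-isometric embeddings. Also, $d(e^{tv},ne^{tv})$ is bounded for $t\ge0$ if every root occurring in $\log n$ is nonnegative on $v$, and it grows linearly otherwise.

**(F2)** The groups $U_\alpha$, $\alpha\in\Pi$, generate $N$. If $\langle\beta,\alpha^\vee\rangle=-k<0$ and $0\ne x\in\mathfrak g_\alpha$, then $(\operatorname{ad}x)^k$ is injective on $\mathfrak g_\beta$, by $\mathfrak{sl}_2$-theory. Consequently the centre of $\mathfrak n$ lies in $\mathfrak d$ if $X$ has no rank one factors.

Call $f:X\to Y$ **tame** if it is Lipschitz and there is a function $\sigma$, with $\log\sigma(R)=o(R)$, having the following property. At most $\sigma(R)$ points of any $1$-separated subset of an $R$-ball are mapped into any one open unit ball.

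A coarse embedding $X\to Y\times\mathbb R^d$ can be made Lipschitz by a bounded change, using a partition of unity and centres of mass. Its $Y$-component is then tame, with $\sigma$ polynomial. It therefore suffices to study tame maps.

Fix a Lipschitz constant and a function $\sigma$, and let $\mathcal F$ be the set of tame maps with these bounds. It is invariant under composition with $G$ and $H$, and closed under locally uniform limits. Hence
$$\Omega=\{f\in\mathcal F:f(1)=1\}$$
is compact and metrizable. The group $S$ acts continuously on $\Omega$ by
$$(f\cdot s)(t)=f(s)^{-1}f(st).$$
Since $S$ is amenable, every nonempty closed invariant subset carries an ergodic invariant probability measure $\mu$.

The map $s\mapsto\int b(f(s))\,d\mu(f)$ is a homomorphism. So
$$L_\mu v=\int b(f(e^v))\,d\mu(f)$$
defines a linear map $\mathfrak a\to\mathfrak a'$.

## 3. Measurable maps preserving root cosets

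Let $\mathcal C\subset\mathfrak a^*$ be the closed cone spanned by $\Pi$. Let $\mathfrak m$ be a finite-dimensional Lie algebra graded by $\mathcal C\setminus\{0\}$, and let $M$ be the corresponding simply connected nilpotent group. Let $V_\alpha\subset M$ be the subgroup given by the weights in $\mathbb R_{>0}\alpha$.

**Lemma 1.** *Let $\Phi:N\to M$ be measurable and put $c(n,u)=\Phi(n)^{-1}\Phi(nu)$. Suppose that, for each indivisible $\alpha\in\Sigma^+$, we have $c(n,u)\in V_\alpha$ for almost every $(n,u)\in N\times U_\alpha$. Then:*

1. *There is a continuous homomorphism $\varphi:D\to M$ with $c(\cdot,w)=\varphi(w)$ a.e., for every $w\in D$.*
2. *For $\alpha\in\Pi$ and $u\in U_\alpha$, the function $c(\cdot,u)$ depends a.e. only on the $U_\alpha$-coordinate in $N/D$.*
3. *Let $\Delta\subset N\times M$ be the graph of $\varphi$. For $\alpha\in\Pi$, let $\Gamma_\alpha\subset U_\alpha\times V_\alpha$ consist of the pairs $(u,u')$ with $u'$ an essential value of $c(\cdot,u)$. Then $\Gamma_\alpha$ normalizes $\Delta$, and $\Gamma_\alpha$ commutes with $\Gamma_\beta$ modulo $\Delta$ when $\alpha\ne\beta$.*

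*Proof.* Translation is continuous for convergence in measure, so the hypothesis holds for every $u$ and a.e. $n$.

Let $\alpha\neq\beta$ be indivisible positive roots, $u\in U_\alpha$ and $w\in U_\beta$. Write $uw=wku$. Then $k$ is a product of elements of groups $U_\gamma$ with $\gamma$ strictly between $\alpha$ and $\beta$. The cocycle identity gives
$$c(n,u)\,c(nu,w)=c(n,w)\,c(nw,k)\,c(nwk,u).\tag{1}$$
For a.e. $n$, all factors lie in the subgroup with weights in the cone spanned by $\alpha,\beta$. Killing the weights off the extreme ray $\mathbb R_{>0}\beta$ defines a homomorphism from this subgroup to $V_\beta$. Applying it to (1) gives
$$c(nu,w)=c(n,w)\quad\text{a.e.}\tag{2}$$
This proves part 2.

If $\beta$ is not simple, (2) and (F2) show that $c(\cdot,w)$ is a.e. constant. Such elements $w$ generate $D$. Part 1 follows, since measurable homomorphisms are continuous.

Let $\alpha\in\Pi$, $u\in U_\alpha$ and $w\in D$. Computing $c(n,uw)$ in two ways gives
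$$c(n,u)\varphi(w)=\varphi(uwu^{-1})c(n,u).$$
So $\Gamma_\alpha$ normalizes $\Delta$.

For distinct simple $\alpha,\beta$, equation (1) becomes
$$c(n,u)c(n,w)=c(n,w)\varphi(k)c(n,u).$$
By part 2, $c(n,u)$ and $c(n,w)$ depend on independent coordinates. The identity therefore holds for all pairs of essential values. ∎

## 4. Proof of Theorem A

A linear map $L:\mathfrak a\to\mathfrak a'$ grades $\mathfrak n'$ by weights in $\mathfrak a^*$.

**Lemma 2.** *Let $g:\mathfrak a\to S'$ be Lipschitz, with $b(g(v))=Lv+o(|v|)$. Then there is $p\in N'$, depending measurably on $g$, with $d(g(v),pe^{Lv})=o(|v|)$.*

*Proof.* It suffices to consider $v$ in a lattice of $\mathfrak a$. Let $q$ range over a finite symmetric generating set of the lattice.

Call an $N'$-valued function $r$ *small* if
$$|\log(e^{-Lv}r(v)e^{Lv})|\le e^{o(|v|)}.$$
Products, inverses and translates of small functions are small. Write $g(v)=n(v)e^{b(g(v))}$. By the hypotheses, each function $n(v)^{-1}n(v+q)$ is small.

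Take a basis $x_1,x_2,\dots$ of $\mathfrak n'$ consisting of root vectors, ordered by height. Let $N_i$ be the normal subgroup whose Lie algebra is spanned by $x_i,x_{i+1},\dots$. We show by induction on $i$ that
$$n(v)=p\,k(v)\,r(v)$$
with $p$ constant, $k(v)\in N_i$ and $r$ small. The case $i=1$ is trivial.

Given such an expression, $k(v)^{-1}k(v+q)$ is small. Let $\zeta(v)$ be the $x_i$-coefficient of $\log k(v)$, and let $\lambda$ be the weight of $x_i$. Then
$$|\zeta(v+q)-\zeta(v)|\le e^{\lambda(v)+o(|v|)}.$$
If $\lambda=0$, put $\zeta_0=\zeta(0)$. Otherwise choose $q$ with $\lambda(q)<0$ and put $\zeta_0=\lim_{j}\zeta(v+jq)$. By the displayed bound, this limit exists and does not depend on $v$.

In both cases, summing the bound gives $|\zeta(v)-\zeta_0|\le e^{\lambda(v)+o(|v|)}$. Now
$$k(v)=\exp(\zeta_0x_i)\,\tilde k(v)\,\exp\big((\zeta(v)-\zeta_0)x_i\big)$$
with $\tilde k(v)\in N_{i+1}$, and the last factor is small. This completes the induction.

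At the end $n(v)=p\,r(v)$, and (F1) gives the estimate. The construction of $p$ uses only limits and products, so it is measurable. ∎

Theorem A follows from the next statement.

**Proposition 3.** *Let $X$ have no rank one factors, and let $\mu$ be any ergodic $S$-invariant probability measure on $\Omega$. Then the conclusion of Theorem A holds with $L=L_\mu$.*

*Proof.* **Step 1: flats.** By Mautner's lemma, $A$-invariant functions in $L^2(\mu)$ are $N$-invariant. So $A$ acts ergodically.

For fixed $v$, the Birkhoff limit of $b(f(e^{kv}))/k$ is $A$-invariant, because $f$ is Lipschitz. It therefore equals $Lv$ a.e. Use a countable dense set of directions and the Lipschitz bound. It follows that the $A$-invariant set
$$\Omega_1=\{f:\ b(f(e^v))=Lv+o(|v|)\}$$
is conull. For $f\in\Omega_1$, let $p(f)$ be given by Lemma 2 applied to $v\mapsto f(e^v)$.

Let $N'_0\subset N'$ be the subgroup of weight zero. Then $Z=N_0'A'$ is the centralizer of $L\mathfrak a$ in $S'$. If $f\cdot s\in\Omega_1$, put
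$$\Psi_f(s)=f(s)\,p(f\cdot s)\,Z .$$
By (F1), this coset consists of exactly those $y\in S'$ with $d(f(se^v),ye^{Lv})=o(|v|)$. In particular $\Psi_f(sa)=\Psi_f(s)$ for $a\in A$.

**Step 2: a boundary map.** Let $M\subset N'$ be the subgroup with weights in $\mathcal C\setminus\{0\}$. It is normalized by $Z$. For a.e. $f$, the coset $\Psi_f(n)$ is defined for $n=1$ and for a.e. $n\in N$.

For $v\in\mathfrak a^+$, the rays $e^{tv}$ and $ne^{tv}$ stay at bounded distance. The weights nonnegative on $\mathfrak a^+$ are those in $\mathcal C$. So (F1) shows that
$$\Psi_f(n)=p(f)\,\Phi_f(n)\,Z$$
for a unique $\Phi_f(n)\in M$.

If $u\in U_\alpha$, the rays $ne^{tv}$ and $nue^{tv}$ stay at bounded distance whenever $\alpha(v)\ge0$. By (F1), every weight occurring in $\Phi_f(n)^{-1}\Phi_f(nu)$ is nonnegative on this half-space. So this element lies in $V_\alpha$.

Lemma 1 now gives homomorphisms $\varphi_f:D\to M$, depending measurably on $f$. We use the same letter for their differentials.

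**Step 3: $\varphi_f$ preserves weights.** For $a\in A$, the element $z=p(f)^{-1}f(a)p(f\cdot a)$ lies in $Z$. The identity $\Psi_{f\cdot a}(n)=f(a)^{-1}\Psi_f(ana^{-1})$ gives $\Phi_{f\cdot a}(n)=z^{-1}\Phi_f(ana^{-1})z$. Hence
$$\varphi_f\circ\operatorname{Ad}a=\operatorname{Ad}z\circ\varphi_{f\cdot a}.\tag{3}$$

Choose $v\in\mathfrak a$ on which distinct weights of $\mathfrak n\oplus\mathfrak n'$ take distinct values, and let $a=e^{tv}$. By Poincaré recurrence, for a.e. $f$ there are sequences $t\to+\infty$ and $t\to-\infty$ along which $p(f\cdot a)$ and $\varphi_{f\cdot a}$ are bounded.

Along these sequences $d(z,e^{tLv})=o(|t|)$, so $\|\operatorname{Ad}(e^{-tLv}z)\|\le e^{o(|t|)}$. Let $x\in\mathfrak g_\gamma\subset\mathfrak d$. By (3), the weight $\lambda$ component of $\varphi_f(x)$ satisfies
$$e^{t(\gamma-\lambda)(v)}\,|\varphi_f(x)_\lambda|\le e^{o(|t|)} .$$
It therefore vanishes unless $\lambda=\gamma$.

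**Step 4: $\varphi_f$ is injective.** The kernel is graded, so by (3) it is an $A$-invariant function of $f$. Hence it is a.e. constant.

Suppose it contains $0\ne x\in\mathfrak g_\gamma$. Scale $x$ so that the points $w_j=\exp(jx)$, $j\in\mathbb Z$, are $1$-separated. We have $\Psi_f(nw_j)=\Psi_f(n)$ for a.e. $(f,n)$. By invariance of $\mu$, it follows that $\Psi_f(w_j)=\Psi_f(1)$ for a.e. $f$ and all $j$.

Choose $v$ with $\gamma(v)=1$. By Egorov's theorem there is a set $E$ with $\mu(E)\ge3/4$ on which $p$ is bounded and
$$d(f(e^{tv}),p(f)e^{tLv})=o(t)$$
uniformly. Each set $\{f\in E:f\cdot w_j\in E\}$ has measure at least $1/2$. So for each $t$ there is $f\in E$, satisfying the equalities above, with $f\cdot w_j\in E$ for at least half of the integers $j\in[1,e^t]$.

For such $j$, write $f(w_j)p(f\cdot w_j)=p(f)z_j$ with $z_j\in Z$. The points $e^{tv}$ and $w_je^{tv}$ are at bounded distance. Their images are within $o(t)$ of $p(f)e^{tLv}$ and $p(f)e^{tLv}z_j$ respectively. Thus $d(1,z_j)=o(t)$, and so $d(1,f(w_j))=o(t)$, uniformly in $j$.

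These points $w_j$ lie in a ball of radius $O(t)$. Their images lie in a ball covered by $e^{o(t)}$ unit balls. Tameness gives $\lfloor e^t\rfloor/2\le e^{o(t)}$, a contradiction.

**Step 5: the subalgebra.** Fix a typical $f$, and take $\Delta$ and $\Gamma_\alpha$ from Lemma 1. In a simply connected nilpotent group, an element normalizes a connected subgroup exactly when its logarithm normalizes the Lie algebra. Two elements commute exactly when their logarithms do. So $\log\Gamma_\alpha$ normalizes $\operatorname{Lie}\Delta$, and
$$[\log\Gamma_\alpha,\log\Gamma_\beta]\subset\operatorname{Lie}\Delta\qquad(\alpha\ne\beta).$$

By Step 3, $\operatorname{Lie}\Delta$ is graded, and so is its normalizer. Moreover, a weight $s\alpha+t\beta$ determines $(s,t)$. Both statements above therefore remain true for the homogeneous components of elements of $\log\Gamma_\alpha$ and $\log\Gamma_\beta$.

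Let $\mathfrak l(\alpha)$ be the algebra generated by the homogeneous components of elements of $\log\Gamma_\alpha$. Then
$$\mathfrak l=\operatorname{Lie}\Delta\oplus\bigoplus_{\alpha\in\Pi}\mathfrak l(\alpha)$$
is a graded subalgebra of $\mathfrak n\oplus\mathfrak m$. The first projection $\pi:\mathfrak l\to\mathfrak n$ is onto, and its kernel has weights only on simple rays.

The kernel of the second projection is $\mathfrak i\oplus0$ for an ideal $\mathfrak i$ of $\mathfrak n$. If $\mathfrak i\ne0$, it contains a nonzero central element $x$, and $x\in\mathfrak d$ by (F2). Then $(x,0)\in\operatorname{Lie}\Delta$, contradicting Step 4.

So $\mathfrak l$ embeds in $\mathfrak n'$. In particular $\Sigma^+\subset L^*\Sigma'^+$, and therefore $L$ is injective. ∎

## 5. Proofs of Theorem B and Corollary D

The implications (a)⇒(b)⇒(c) are clear. Assume (c), and take $L,\mathfrak l,\pi$ as above. It suffices to prove:

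$(*)$ *For each $\alpha\in\Pi$, the map $\pi:\mathfrak l(\alpha)\to\mathfrak u_\alpha$ has a section that is a graded homomorphism.*

Indeed, combine these sections with the unique graded section over $\mathfrak d$. The sum of two positive roots lies on a simple ray only if both roots lie on that ray. Since $\pi$ is injective in all other weights, the combined section is a homomorphism $\mathfrak n\to\mathfrak n'$. Together with $L$, it defines an AN-map.

Condition $(*)$ is trivial when $\dim\mathfrak u_\alpha=1$. This proves Theorem B(1).

### Equal rank

Identify $\mathfrak a$ with $\mathfrak a'$ by $L$, so that $\Sigma^+\subset\Sigma'^+$. Suppose $(*)$ fails at $\alpha$. Then $\ker\pi\cap\mathfrak l(\alpha)\ne0$. Also $2\alpha\in\Sigma'$, since otherwise any graded linear section would do. So $\alpha=\epsilon_1$ in a component of $\Sigma'$ of type $BC$, with roots $\pm\epsilon_i$, $\pm2\epsilon_i$, $\pm\epsilon_i\pm\epsilon_j$.

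Let $\beta\in\Pi$ be adjacent to $\alpha$. The space $\ker\pi\cap\mathfrak l(\alpha)$ commutes with the weight space $\mathfrak l_\beta\ne0$. By (F2) for $H$, the $\epsilon_1$-coefficient of $\beta$ is nonnegative. Since $\alpha+\beta$ is a root, we may take $\beta=\epsilon_2$. Neither $2\alpha+\beta$ nor $\alpha+2\beta$ is a root, so $\alpha,\beta$ span an $A_2$ in $\Sigma$.

Suppose a third simple root $\delta$ is adjacent to $\alpha$ or $\beta$. Then $\alpha+\beta+\delta$ is a root.

- If $\delta$ is adjacent to $\alpha$, then as above we may take $\delta=\epsilon_3$. But $\epsilon_1+\epsilon_2+\epsilon_3$ is not a root.
- If $\delta$ is adjacent to $\beta$, then $\beta+\delta$ is also a root, which forces $\delta=\epsilon_3-\epsilon_2$ after relabelling. By (F2) for $H$, $2\beta+\delta$ is a weight of $\mathfrak l$, hence a root of $G$. In $\Sigma$ it makes an obtuse angle with $\alpha$. So $\alpha+2\beta+\delta=\epsilon_1+\epsilon_2+\epsilon_3$ is a root, which is again false.

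Thus $(*)$ can fail only on a non-split $A_2$ factor, with $\Sigma'$ non-reduced. It remains to prove $(*)$ in this case under assumption (b). We use two published theorems.

- **Lang–Schroeder [LS].** Let $r=\operatorname{rank}Y$. If a quasi-isometric embedding $\mathbb R^r\to Y$ stays at sublinear distance from a maximal flat, then its image is at Hausdorff distance from that flat bounded in terms of $Y$ and the quasi-isometry constants.
- **Pansu [P].** A Lipschitz map between Carnot groups is a.e. differentiable, and its differentials are graded homomorphisms.

Choose $\mu$ supported on quasi-isometric embeddings with fixed constants, and carry out the construction above. Fix a typical $f$, write $\Phi=\Phi_f$, and replace $f$ by $p(f)^{-1}f$. Now $Z=A'$. By [LS], $f(nA)$ is uniformly Hausdorff close to $\Phi(n)A'$ for a.e. $n$.

For $m$ in $U_\alpha$ or $V_\alpha$, write $\log m=\sum_s x_{s\alpha}$ and put $\|m\|=\max_s|x_{s\alpha}|^{1/s}$. Use the same notation for other roots. By (F1), the distance from $e^v$ to the flat $mA$ (or $mA'$) is bounded exactly when $e^{-\alpha(v)}\|m\|$ is bounded.

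Let $\gamma=\alpha+\beta$ and fix $0\neq x\in\mathfrak g_\gamma$. Given nontrivial $u\in U_\alpha$ and $w\in U_\beta$, choose $v$ with $e^{\alpha(v)}=\|u\|$ and $e^{\beta(v)}=\|w\|$. Below, all bounds are independent of $u$, $w$ and the typical element $n$.

The point $q=ne^v$ is near $nA$, $nuA$ and $nwA$. So $f(q)$ is near some point $\Phi(n)e^{v'}$, and near the flats $\Phi(nu)A'$ and $\Phi(nw)A'$. This gives
$$\|c(n,u)\|\,\|c(n,w)\|\lesssim e^{\gamma(v')}.$$

Choose $j\in\mathbb Z$ with $2^j\asymp e^{\gamma(v')}$, and put $z=\exp(2^jx)$. The flat $\Phi(nz)A'=\Phi(n)\varphi(z)A'$ passes near $f(q)$. Since $f$ is a quasi-isometric embedding, $nzA$ passes near $q$. So $2^j\lesssim e^{\gamma(v)}$, and therefore
$$\|c(n,u)\|\,\|c(n,w)\|\lesssim\|u\|\,\|w\|.$$

Fix $w\ne1$. The function $c(\cdot,w)$ is not a.e. trivial, because $\mathfrak l\to\mathfrak m$ is injective. The two factors on the left depend on independent coordinates. Hence $\|c(n,u)\|\lesssim\|u\|$ for every $u$ and a.e. $n$.

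Let $F$ be the composition of $\Phi$ with the projection $M\to V_\alpha$. It depends a.e. only on the coordinate $y\in U_\alpha\cong\mathbb R^k$ of $n$, and $F(y)^{-1}F(y+u)=c(n,u)$. So $F$ agrees a.e. with a Lipschitz map into the Carnot group $V_\alpha$.

The pairs $(u,F(y)^{-1}F(y+u))$ lie in $\exp\mathfrak l(\alpha)\subset U_\alpha\times V_\alpha$, which is closed and invariant under dilations. This group therefore contains the graph of a Pansu differential of $F$. That graph is the section required in $(*)$. Theorem B follows. ∎

### Proof of Corollary D

(1) Choose a nonzero iterated bracket of simple root vectors whose weight is the highest root of $G$. Every simple root occurs in it. Lift the vectors to weight vectors in $\mathfrak l$. The lifted bracket has a nonzero component in some simple factor $H_j$ of $H$.

So the highest root of $H_j$ has height at least the length of the bracket. Moreover, every simple root of $G$ is the pullback under $L$ of a root of $H_j$, which gives the rank inequality. Hyperbolic groups quasi-isometrically embed in real hyperbolic spaces [BoS], so the last assertion follows.

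(2) The heights are $2n-1$ and $m-1$, so part 1 gives necessity. The inclusion $Sp_{2n}\subset SL_{2n}$ gives sufficiency.

(3) Sufficiency follows from $SL_{n+1}(\mathbb R)\subset SO(n+1,n+1)$. By part 1, it remains to exclude $p=n$. In that case $L$ identifies the roots $x_i-x_j$ ($0\le i,j\le n$, $i\neq j$) with roots of $B_n$.

Suppose they are all long. Then the $n$ roots $x_i-x_0$ have pairwise inner product $1$. Their supports are two-element subsets of $\{1,\dots,n\}$ meeting pairwise in exactly one point. Since $n\ge4$, they share a common point. This requires $n+1$ coordinates, a contradiction.

So some root is short. Short roots are those with odd coordinate sum. Hence the indices split into two nonempty classes, with $x_i-x_j$ short exactly when $i,j$ lie in different classes. There are only $n$ short root lines, so one class is a singleton $\{l\}$.

Two of the other indices lie on the same side of $l$. They give $\alpha,\beta,\alpha+\beta\in\Sigma^+$ with $\alpha$ and $\alpha+\beta$ short. By (F2) for $H$, $2\alpha+\beta$ is a weight of $\mathfrak l$. It is neither a root of $A_n$ nor on a simple ray, a contradiction. ∎

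## 6. Proof of Theorem C

We show that every $f\in\mathcal F$ is at bounded distance from a totally geodesic homothetic embedding.

Let $B,B'$ be the spaces of chambers at infinity, with visual probability measures $\nu_x,\nu'_y$. Let $\mathcal A$ be the apartment at infinity of $A$. Let $C_+\in\mathcal A$ be the chamber fixed by $S$, and $C_-\in\mathcal A$ its opposite. The map $n\mapsto nC_-$ identifies $N$ with the conull set of chambers opposite $C_+$.

Let $\mathcal L$ be the finite set of linear isomorphisms $L:\mathfrak a\to\mathfrak a'$ with $\Sigma^+\subset L^*\Sigma'^+$. By Proposition 3, it contains $L_\mu$ for every ergodic $\mu$. Since the numbers of hyperplanes agree, each $L\in\mathcal L$ is an isomorphism of hyperplane arrangements taking $\mathfrak a^+$ onto $\mathfrak a'^+$. Put
$$\Lambda(v)=\operatorname{conv}\{Lv:L\in\mathcal L\}.$$

### Step 1: drift

We claim that for **every** $f\in\mathcal F$ and a.e. $n\in N$,
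$$\operatorname{dist}\big(-b(f(ne^{-v})),\Lambda(v)\big)=o(|v|),\qquad v\in\overline{\mathfrak a^+}.\tag{4}$$

Fix $v\in\mathfrak a^+$ and $\varepsilon>0$. Let $\eta$ be normalized Haar measure on a ball in $N$. We first show that there is an integer $T$ such that
$$\operatorname{dist}\Big(-\frac1T\int b(f(ne^{-Tv}))\,d\eta(n),\ \Lambda(v)\Big)<\varepsilon\quad\text{for all }f\in\Omega.\tag{5}$$

Otherwise choose a counterexample $f_T$ for each $T$. Let $\mu_T$ be the law of $f_T\cdot ne^{-kv}$, where $n$ has law $\eta$ and $k$ is uniform in $\{0,\dots,T-1\}$. Let $\mu$ be a limit point of these measures.

The measure $\mu$ is $e^v$-invariant. It is also $N$-invariant, since $e^{-kv}ue^{kv}\to1$ for $u\in N$ and $\eta$ is absolutely continuous. By telescoping, the vector $I=-\int b(f(e^{-v}))\,d\mu$ is at distance at least $\varepsilon$ from $\Lambda(v)$.

By the cocycle identity, translating $\mu$ by $A$ does not change $I$. Averaging over $A$ thus gives an $S$-invariant measure with the same $I$. Its ergodic decomposition shows that $I\in\Lambda(v)$. This contradiction proves (5).

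Now let $a=e^{-Tv}$ and $s_k=n_1a\cdots n_ka$, with the $n_i$ independent of law $\eta$. The product
$$m=n_1\,(an_2a^{-1})\,(a^2n_3a^{-2})\cdots$$
converges, and $d(s_k,ma^k)$ is uniformly bounded. The law of $m$ has compact support. It has bounded density, because $n_1$ does and is independent of the other factors.

Let $f\in\Omega$. The increments of $-b(f(s_k))$ are uniformly bounded. By (5), applied to $f\cdot s_k$, their conditional means lie within $\varepsilon T$ of the convex set $T\Lambda(v)$. Azuma's inequality, summed over $k$, shows that
$$\operatorname{dist}\big(-b(f(me^{-tv})),\,t\Lambda(v)\big)\le2\varepsilon t+R\quad\text{for all }t\ge0\tag{6}$$
with probability tending to $1$ as $R\to\infty$, uniformly in $f$.

Apply this to all $f\cdot g$ with $g\in N$. By Fubini's theorem, for Haar-a.e. $m$ the bound (6) holds with some $R$. Let $\varepsilon\to0$ along a sequence, and let $v$ range over a countable dense subset of $\mathfrak a^+$. The left side of (4) is Lipschitz in $v$, so (4) follows.

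### Step 2: the boundary map

Give $N'$ a left-invariant Riemannian metric. If $y(t)=n'(t)e^{b(t)}$ is a Lipschitz path in $S'$, then
$$\operatorname{length}(n')\lesssim\int\max_{\lambda\in\Sigma'^+}e^{\lambda(b(t))}\,dt .\tag{7}$$

For $v\in\mathfrak a^+$, the set $\Lambda(v)$ is a compact subset of $\mathfrak a'^+$. By (4) and (7), the $N'$-component of $f(ne^{-tv})$ converges to some $\Phi(n)\in N'$, for a.e. $n$. Applying (7) to segments joining two such rays shows that $\Phi(n)$ does not depend on $v$.

Define a Borel map $\xi_f:B\to B'$ by requiring $\xi_f(nC_-)=\Phi(n)C'_-$ a.e. This definition is intrinsic. For a.e. $C$, the measures $\nu'_{f(x)}$ converge to the point mass at $\xi_f(C)$ as $x$ follows a ray to an interior point of $C$. Hence
$$\xi_{h\circ f\circ g}=h\circ\xi_f\circ g\quad\text{a.e.},\qquad g\in G,\ h\in H.$$

There are constants $R_0,\delta_0>0$ such that, for every $f\in\mathcal F$ and every $C'\in B'$:

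- **(T1)** $\xi_f(C)$ is opposite $C'$ for a.e. $C$.
- **(T2)** For a set of $C$ of $\nu_1$-measure at least $\delta_0$, the flat joining $C'$ to $\xi_f(C)$ passes within $R_0$ of $f(1)$.

To see this, compose with an element of $H$ so that $C'=C'_+$ and $f(1)=1$. Then (T1) holds by definition. For (T2), fix $v$, a small $\varepsilon$, and $R$ such that (6) has probability at least $1/2$. On that event, (7) confines $\Phi(m)$ to a fixed compact set. The flat in question is $\Phi(m)A'$, and the law of $mC_-$ is at most a constant times $\nu_1$.

From now on write $\xi=\xi_f$.

### Step 3: adjacency

We show that $\xi$ sends almost every pair of adjacent chambers to equal or adjacent chambers. Almost every such pair has the form $(nC_-,nuC_-)$, where $\alpha\in\Pi$, $u\in U_\alpha$, and both $n$ and $nu$ satisfy (4).

Choose $v_0$ with $\alpha(v_0)=0$ and all other simple roots positive on $v_0$. For each $L\in\mathcal L$, exactly one root in $\Pi'$ vanishes on $Lv_0$, and the others are positive. So there is $\kappa>0$ such that the sum of any two distinct roots in $\Pi'$ is at least $5\kappa$ on $\Lambda(v_0)$.

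By (4), there are $\alpha'\in\Pi'$ and a sequence $t\to\infty$ along which every root in $\Pi'\setminus\{\alpha'\}$ is at most $-2\kappa t$ on $b(f(ne^{-tv_0}))$.

Choose $v_1\in\mathfrak a^+$ close to $v_0$. Consider the path that comes in from infinity along $ne^{-sv_1}$, $s\ge t$, follows the geodesic segments
$$ne^{-tv_1}\to ne^{-tv_0}\to nue^{-tv_0}\to nue^{-tv_1},$$
and leaves along $nue^{-sv_1}$, $s\geq t$. The middle segment has bounded length. For large $t$, the values of $b\circ f$ on this path satisfy the following bounds.

- On the three segments, the simple roots other than $\alpha'$ are at most $-\kappa t$, by the Lipschitz bound. The root $\alpha'$ is at most $o(t)$, by (4).
- On the two rays, all simple roots are at most $-2\kappa_1s$, for some fixed $\kappa_1\in(0,\kappa)$.

Define $v'\in\mathfrak a'$ by $\alpha'(v')=0$ and $\beta'(v')=\kappa_1$ for the other simple roots $\beta'$. Translate the image path on the left by $e^{tv'}$ and apply (7). We find that
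$$e^{tv'}\,\Phi(n)^{-1}\Phi(nu)\,e^{-tv'}$$
has $N'$-distance at most $e^{o(t)}$ from $1$. Since $N'$ is nilpotent, its logarithm also has norm at most $e^{o(t)}$.

So no root positive on $v'$ occurs in that logarithm. Thus $\Phi(n)^{-1}\Phi(nu)\in U'_{\alpha'}$, which proves the claim.

### Step 4: apartments

By Step 3, (T1) and Fubini's theorem, the following holds for a.e. $g\in G$. On $g\mathcal A$, the map $\xi$ does not increase gallery distance, and it sends opposite chambers to opposite chambers.

The two buildings have the same gallery diameter, namely the number of hyperplanes. Every chamber of $g\mathcal A$ lies on a minimal gallery from any given chamber to its opposite. So $\xi$ preserves gallery distance on $g\mathcal A$, and maps it into the apartment spanned by $\xi(gC_+)$ and $\xi(gC_-)$. The numbers of chambers agree, so it maps onto that apartment.

Such an isometry preserves weak orders. It therefore preserves rank two residues, which are the intervals below joins of two atoms. Hence it is an isomorphism of Coxeter complexes. Let $\tau_g:\Pi\to\Pi'$ be its map on types.

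The function $g\mapsto\tau_g$ is right invariant under the normalizer of $A$. The value $\tau_g(\alpha)$ is determined by the images of $gC_+$ and its $\alpha$-neighbour in $g\mathcal A$. So it is also right invariant under $U_\beta$ for all indivisible positive $\beta\ne\alpha$. Since $X$ is irreducible of rank at least two, these subgroups together generate $G$. Thus $\tau_g$ is a.e. equal to a constant $\tau$.

### Step 5: equivariance

Consider the closed subgroup
$$\mathcal R=\{(g,h)\in G\times H:\ \xi\circ g=h\circ\xi\ \text{a.e.}\}.$$
We show that it projects onto $G$.

For a.e. $g_0$, the conclusion of Step 4 holds on $g_0n\mathcal A$ for a.e. $n$. Fix such a $g_0$. After composing $f$ and $\xi$ with isometries, assume that $g_0=1$ and $\xi(C_+)=C'_+$.

The type map $\tau$ is induced by a linear isomorphism $J:\mathfrak a\to\mathfrak a'$ of hyperplane arrangements taking $\mathfrak a^+$ to $\mathfrak a'^+$. For a.e. $n$,
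$$\xi(nC)=\Phi(n)\,J(C)\quad\text{for all }C\in\mathcal A .$$

Grade $\mathfrak n'$ using $J$. An element $u\in U_\gamma$ fixes the half-apartment $\{\gamma\ge0\}$. So $c(n,u)=\Phi(n)^{-1}\Phi(nu)$ fixes its image under $J$, and lies in $V_\gamma$ by (F1). Lemma 1 therefore applies with $M=N'$.

Let $\alpha,\beta\in\Pi$ be adjacent. By Step 4, almost all pairs of distinct adjacent chambers have distinct images. So there is $(w,w')\in\Gamma_\beta$ with $w'\ne1$.

Let $(u,u'),(u,u'')\in\Gamma_\alpha$. The commutator of $(1,u'^{-1}u'')$ with $(w,w')$ lies in $\Delta\cap(1\times N')$, so it is trivial. Hence all homogeneous components of $\log(u'^{-1}u'')$ commute with all those of $\log w'$. The roots $\tau\alpha$ and $\tau\beta$ make an obtuse angle, so (F2) forces $u'=u''$.

Thus $c(\cdot,u)$ is a.e. constant for all $u$ in the simple root groups, and hence for all $u\in N$. It follows that $\Phi(n)=m_0\varphi(n)$ a.e., for a constant $m_0$ and a homomorphism $\varphi:N\to N'$. Then $(u,m_0\varphi(u)m_0^{-1})\in\mathcal R$ for all $u\in N$.

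Undoing the normalization, the projection of $\mathcal R$ contains almost every conjugate of $N$. Two opposite conjugates generate $G$, so the projection is onto.

By Levi's theorem, $\operatorname{Lie}\mathcal R\to\mathfrak g$ splits. We obtain a homomorphism $\rho:\widetilde G\to H$ from the universal cover, with $\xi\circ g=\rho(g)\circ\xi$ a.e. for each $g$. It is nontrivial, since $\xi$ is not a.e. constant by (T1).

The Karpelevich–Mostow theorem [M] states that a Cartan involution of a semisimple subalgebra of $\mathfrak h$ extends to a Cartan involution of $\mathfrak h$. It provides a $\rho$-equivariant totally geodesic embedding $j:X\to Y$. This embedding is homothetic because $X$ is irreducible.

### Step 6: bounded distance

For $y\in Y$, let $E(y)$ be the set of pairs $(C_1,C_2)$ such that $\xi(C_1)$ and $\xi(C_2)$ are opposite and the flat joining them passes within $R_0$ of $y$. We claim that
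$$Y_0=\{y:\ (\nu_1\times\nu_1)(E(y))\ge\delta_0\}$$
is bounded.

Otherwise some sequence $y_k\in Y_0$ converges to a point $y_\infty$ of the visual boundary. The set $\limsup E(y_k)$ has measure at least $\delta_0$. For each pair in it, the corresponding flat has $y_\infty$ in its boundary.

By Step 4, for a.e. pair $(gC_+,gC_-)$ the chambers of this flat are the $\xi(gC)$ with $C\in\mathcal A$. Fix a chamber containing $y_\infty$. By (T1), for a.e. $g$ all the $\xi(gC)$ are opposite this chamber, so none contains $y_\infty$. This contradiction proves the claim.

For each $g\in\widetilde G$, the map $\rho(g)^{-1}\circ f\circ g$ belongs to $\mathcal F$ and has boundary map $\xi$. By (T2), the point $\rho(g)^{-1}f(g\cdot1)$ lies in $Y_0$. Therefore
$$d\big(f(g\cdot1),\,j(g\cdot1)\big)=d\big(\rho(g)^{-1}f(g\cdot1),\,j(1)\big)$$
is bounded independently of $g$. ∎
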